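\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\g}{\mathfrak g}\newcommand{\HH}{\mathcal H}\newcommand{\WW}{\mathcal W}
\newcommand{\bb}{\mathbf b}\newcommand{\bs}{\mathbf s}\newcommand{\ee}{\mathbf e}
\newcommand{\xx}{\mathbf x}\newcommand{\pp}{\mathbf p}
\newcommand{\HD}{\dim_H}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GL}{GL}

\title[A Khintchine--Jarn\'ik theorem for fractals in quadrics]{A Khintchine--Jarn\'ik theorem for self-similar subsets of quadratic hypersurfaces and flag varieties}
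\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a zero--full law for Hausdorff measures of the set of intrinsically $\psi$-approximable points in a smooth image of a self-similar set in a rational quadric. It contains the analogue of Khintchine's theorem, and for exponents near the Dirichlet exponent it replaces an upper bound of L.~Fishman, K.~Merrill and D.~Simmons ('15) by an exact dimension formula. The law holds more generally on flag varieties whose parabolic subgroup has abelian unipotent radical. It rests on the exponential equidistribution of self-similar measures along abelian horospheres of simple Lie groups, which we prove without using a projection theorem.
\end{abstract}
\maketitle

\section{Introduction}

Let $\psi:\N\to(0,\infty)$ be nonincreasing. By the theorems of Khintchine and Jarn\'ik, the set of $\xx\in\R^k$ for which
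\begin{equation}\label{approx}
\left\|\xx-\frac\pp q\right\|<\psi(q)
\end{equation}
has infinitely many rational solutions has zero or full Hausdorff measure $\HH^s$, $0<s\le k$, according as $\sum q^k\psi(q)^s$ converges or diverges.

Now let $Z\subset\R^{k+1}$ be a quadratic hypersurface defined over $\Q$. We assume that $Z$ has a rational point and that its projective closure is nonsingular. Let $W_Z(\psi)$ be the set of $\xx\in Z$ for which \eqref{approx} has infinitely many reduced solutions $\pp/q$ \emph{lying in $Z$}, and put
\[
\omega_Z(\xx)=\sup\{c:\xx\in W_Z(q\mapsto q^{-c})\},\qquad W_{c,Z}=\{\omega_Z>c\}.
\]
This kind of approximation is called intrinsic. Its metric theory is due to Kleinbock and Merrill \cite{KMe} for spheres and to Fishman, Kleinbock, Merrill and Simmons \cite{FKMS} in general. One has $\omega_Z=1$ almost everywhere, and the points of $W_{1,Z}$ are called very well approximable.

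A basic question, which for the Cantor set goes back to Mahler, is whether a fractal subset inherits the metric theory of the space around it. Adapting an argument of Pollington and Velani \cite{PV}, Fishman, Merrill and Simmons \cite{FMS} proved that
\begin{equation}\label{fms}
\HD(W_{c,Z}\cap S)\le\delta-\alpha\left(1-\frac1c\right)
\end{equation}
whenever $S$ is the image under a chart of the support of an absolutely $\alpha$-friendly, Ahlfors $\delta$-regular measure. Here necessarily $\alpha\le1$. They pointed out that there is no lower bound in this generality, since $S$ may consist of badly approximable points. The main examples of such measures are self-similar, and for these we obtain the exact answer near $c=1$.

Call $S\subset Z$ a \emph{smooth self-similar set} if $S=\Psi(K)$, where $K\subset\R^k$ is a self-similar set satisfying the open set condition and lying in no affine hyperplane, and $\Psi$ is a smooth coordinate chart of $Z$ defined near $K$. No arithmetic condition is imposed on $K$ or on $\Psi$.

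\begin{theorem}\label{main}
Suppose that the quadratic form defining the projective closure of $Z$ does not have signature $(2,2)$. Let $S\subset Z$ be a smooth self-similar set of dimension $\delta$. There is $s_0\in(0,\delta)$ such that for all $s\in(s_0,\delta]$ and all nonincreasing $\psi$,
\[
\HH^s(W_Z(\psi)\cap S)=
\begin{cases}
0&\text{if }\sum_q q^{k-1}\psi(q)^{k-\delta+s}<\infty,\\
\HH^s(S)&\text{if }\sum_q q^{k-1}\psi(q)^{k-\delta+s}=\infty.
\end{cases}
\]
\end{theorem}

The case $s=\delta$ is Khintchine's theorem for the natural measure on $S$. Taking $\psi$ to be a power gives the following.

\begin{corollary}\label{dimension}
There is $c_1>1$ such that for $1\le c<c_1$,
\[
\HD(W_{c,Z}\cap S)=\HD(\{\omega_Z=c\}\cap S)=\delta-k\left(1-\frac1c\right).
\]
In particular, the very well approximable points have full dimension in $S$.
\end{corollary}

The proof uses only the homogeneous structure of $Z$, and we give it in the following setting. Let $\mathbf G\subset\SL_N$ be a connected $\Q$-group such that $G=\mathbf G(\R)^\circ$ has simple Lie algebra $\g$, and fix a grading
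\[
\g=\g_{-1}\oplus\g_0\oplus\g_1,\qquad \g_1=\R^k,\quad k\ge1.
\]
Put $u(\bs)=\exp(\bs)$ for $\bs\in\g_1$, and let $(a_t)$ be the one-parameter subgroup with $\Ad(a_t)=e^{it}$ on $\g_i$, $i=-1,0,1$.

\begin{theorem}\label{flag}
Suppose that $G$ acts irreducibly on $\R^N$, and that $\g_{-1}\oplus\g_0$ is the stabilizer of the line through a primitive vector $\ee\in\Z^N$. Define $c_0>0$ by $a_t\ee=e^{-t/c_0}\ee$. Let $Z=G[\ee]$ be the orbit of this line in projective space, and let $W_Z(\psi)$ be the set of points of $Z$ which lie within $\psi(\|\pp\|_\infty)$ of $[\pp]$ for infinitely many primitive $\pp\in\Z^N$ with $[\pp]\in Z$. Then the conclusion of Theorem \ref{main} holds for every smooth self-similar set in $Z$, with the series
\[
\sum_q q^{kc_0-1}\psi(q)^{k-\delta+s}.
\]
\end{theorem}

For a quadric, $\mathbf G$ is the special orthogonal group and $c_0=1$. Signature $(2,2)$ is the one case in which $\g$ is not simple. Other examples are projective space, with $c_0=1+1/k$, and the Grassmannian of $m$-planes in $\R^{m+m'}$, with $c_0=1/m+1/m'$. Khintchine's theorem for Lebesgue measure on flag varieties is due to de Saxc\'e \cite{dS}.

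Theorem \ref{flag} is deduced from an equidistribution theorem. Let $\Gamma=G\cap\SL_N(\Z)$, view $X=G/\Gamma$ as a set of lattices in $\R^N$, and let $m_X$ be its invariant probability measure. Put $\hgt(x)=\max(1,1/\lambda_1(x))$, where $\lambda_1(x)$ is the length of a shortest nonzero vector of $x$. Let $\|f\|$ be the sum of the supremum norm and the Lipschitz constant of $f$.

\begin{theorem}\label{equi}
Let $\mu$ be an absolutely friendly self-similar measure on $\R^k$, and let $\mathcal L\subset\GL_k(\R)$ be compact. There are $C,\kappa>0$ such that for all $x\in X$, $L\in\mathcal L$, $t\ge0$ and $f:X\to\R$ with $\|f\|<\infty$,
\[
\left|\int f\big(a_tu(L\bb)x\big)\,d\mu(\bb)-\int f\,dm_X\right|\le C\hgt(x)e^{-\kappa t}\|f\|.
\]
\end{theorem}

The closest earlier results concern approximation in $\R^k$, that is, the group $\SL_{k+1}(\R)$. After work of Khalil and L\"uthi \cite{KL} and Yu \cite{Yu}, B\'enard, He and Zhang \cite{BHZ1,BHZ2} proved equidistribution and Khintchine's theorem in that case, without any separation condition. Shao \cite{Shao} extended their results to smooth images. Following Yu and Chen \cite{Chen}, He and Liao \cite{HL1,HL2} deduced the analogue of the dimension formula for self-similar sets in $\R^k$, and showed that the critical Hausdorff measure is infinite when $\psi$ is a power. The zero--full law for $s<\delta$ and general $\psi$ appears to be new even in $\R^k$.

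Those proofs study a random walk on $X$ by means of discretized projection theorems. On a quadric there are two obstacles. The linear parts of the similarities and the derivatives of $\Psi$ need not be induced by elements of $G$, so there is no random walk on $X$ to study. Moreover, the transversality required by the projection theorems can fail for orthogonal groups, as B\'enard and He explain in their work on Zariski dense walks \cite{BH}. Our proof is different. Its only input from additive combinatorics is Khalil's flattening theorem \cite{Kh} for $\mu$ itself.

We do not compute $s_0$, and some restriction on $s$ is necessary. For the middle-third Cantor set in the projective line, the points of exponent at least $c$ have dimension at least $\delta/c$ \cite{LSV}, which exceeds $\delta-1+2/c$ when $c$ is large. The conjecture of Bugeaud and Durand \cite{BD}, which predicts this dimension for all $c$, is not settled here.

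\section{Definitions}

\noindent\textbf{Convention.} We write $A\lesssim B$ if $A\le CB$ for a constant $C$ depending only on data that have been fixed, and $A\asymp B$ if $A\lesssim B\lesssim A$.

\subsection{Self-similar and absolutely friendly measures}
Let $(\phi_i)_{i\in I}$ be finitely many contracting similarities of $\R^k$ with attractor $K$. After a translation we assume $0\in K$. Given positive weights $p_i$ with sum $1$, let $\PP$ be the Bernoulli measure on $\Omega=I^\N$. The self-similar measure $\mu$ is the image of $\PP$ under the coding map $\Omega\to K$. A finite word $w$ has a cylinder $[w]$, a weight $p_w=\PP([w])$, and a map
\[
\phi_w(\bb)=r_wO_w\bb+\bb_w
\]
with $O_w$ orthogonal. Put $K_w=\phi_w(K)$, so that $\bb_w\in K_w$. Let $\WW(t)$ be the set of words with $r_w\le e^{-t}$ which have no proper prefix with this property. Their cylinders partition $\Omega$, they satisfy $r_w\asymp e^{-t}$, and the letters following such a prefix are independent of it and have law $\PP$.

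A compactly supported measure $\nu$ is \emph{absolutely $\alpha$-friendly} if it is doubling and, for every ball $B$ of small radius $\rho$ centered on its support, the part of $B$ within $\eps\rho$ of any affine hyperplane has measure $\lesssim\eps^\alpha\nu(B)$. We use three facts about such measures.
\begin{itemize}
\item[(F1)] For each degree there is $\alpha'>0$ such that nonzero polynomials $P$ of at most that degree satisfy $\nu\{\bs\in B:|P(\bs)|<\eps\sup_B|P|\}\lesssim\eps^{\alpha'}\nu(B)$ \cite[Proposition 7.3]{KLW}. The same bound follows for the part of $B$ within $\eps\rho$ of the zero set of $P$.
\item[(F2)] The image of $\nu$ under a smooth diffeomorphism is absolutely friendly \cite[\S3.2]{FMS}.
\item[(F3)] For each $\eta>0$ there is $c>0$ such that for $T\ge1$, the set $\{|\zeta|\le T:|\widehat\nu(\zeta)|>T^{-c}\}$ is covered by $O(T^\eta)$ unit balls. This is \cite[Corollary 1.8]{Kh}. It is stated there as a bound on Lebesgue measure, which is equivalent because $\widehat\nu$ is Lipschitz.
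\end{itemize}

Suppose that the open set condition holds, that $K$ lies in no hyperplane, and that $p_i=r_i^\delta$. Then $\mu$ is the normalized restriction of $\HH^\delta$ to $K$, and it is Ahlfors $\delta$-regular and absolutely friendly \cite[Theorem 2.3]{KLW}. A ball of radius $e^{-t}$ meets boundedly many $K_w$ with $w\in\WW(t)$. Hence $\HH^s$ can be computed, up to a constant factor, in $\Omega$, using covers by cylinders and giving $[w]$ diameter $r_w$.

\subsection{Facts about $X$}
We give $X$ the quotient of a right-invariant Riemannian metric on $G$. The injectivity radius at $x$ is $\gtrsim\hgt(x)^{-N}$. The action of $G$ is exponentially mixing \cite[\S2.4]{KM96}, \cite[\S3]{KM99}: there are $\kappa_0>0$ and an $L^2$ Sobolev norm $\mathcal S$ such that
\begin{equation}\label{mixing}
\left|\int f_1\cdot(f_2\circ g)\,dm_X-\int f_1\,dm_X\int f_2\,dm_X\right|\lesssim\|g\|^{-\kappa_0}\mathcal S(f_1)\mathcal S(f_2).
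\end{equation}
By smoothing, the same holds with $\|\cdot\|$ in place of $\mathcal S$ after decreasing $\kappa_0$.

\begin{lemma}\label{nondeg}
For $\xi\in\R^k$ and $v\in\g_{-1}$, the quadratic form $\bs\mapsto\xi\cdot[\bs,[\bs,v]]$ on $\g_1$ has norm $\gtrsim|\xi||v|$.
\end{lemma}
\begin{proof}
By compactness it suffices to show that $\operatorname{Kill}(v',[\bs,[\bs,v]])$ does not vanish identically when $v,v'\in\g_{-1}$ are nonzero. We may assume that $\g$ is a complex simple Lie algebra. Indeed, either its complexification is simple, or $\g$ is itself complex, and a complex quadratic form vanishes if its real part does. The pairs of lines $([v],[v'])$ for which the form vanishes make up a projective variety invariant under $\exp(\g_0)$. If it is nonempty, it contains a point fixed by a Borel subgroup of this group. Since $\g_{-1}$ is an irreducible $\g_0$-module, both lines are then its highest weight line, which is a root space. Taking $\bs$ in the opposite root space gives a contradiction.
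\end{proof}

\begin{lemma}\label{nondiv}
Let $\nu$ be absolutely friendly and let $\mathcal L\subset\GL_k(\R)$ be compact. There is $\kappa_1>0$ such that for all $x\in X$, $L\in\mathcal L$, $t\ge0$ and $M\ge1$,
\[
\nu\{\bs:\hgt(a_tu(L\bs)x)>M\}\lesssim\hgt(x)M^{-\kappa_1}.
\]
\end{lemma}
\begin{proof}
Let $v\ne0$ lie in an exterior power of $\R^N$. The span of $u(\R^k)v$ contains a nonzero vector fixed by $u(\R^k)$. Such a vector has only nonnegative $a_t$-weights, since a fixed vector of weight $\chi$ generates a submodule whose weights are at most $\chi$ and sum to zero. So the component of $u(L\bs)v$ of nonnegative weight is a nonzero polynomial in $\bs$. Fix a small ball $B$ centered on the support of $\nu$. By (F1) and compactness, the supremum of $|a_tu(L\bs)v|$ over $B\cap\operatorname{supp}\nu$ is $\gtrsim|v|$.

Thus for every nontrivial subgroup of $x$, the covolume of its image under $a_tu(L\bs)$ has supremum $\gtrsim\hgt(x)^{-N}$ there. By (F1) these covolumes are uniformly good functions of $\bs$. Quantitative nondivergence \cite[Theorem 4.3]{KLW} now bounds the measure of our set in $B$ by a constant times a positive power of $\hgt(x)^N/M$. Take this power to be at most $1/N$, and cover the support by finitely many balls.
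\end{proof}

\section{Proof of the Equidistribution Theorem}

\subsection{Strategy of the proof}
We follow the entropy of the translated measure as it moves between scales. The flow carries entropy in the direction $\g_1$ to coarser scales and entropy in the direction $\g_{-1}$ to finer scales. Each new letter shears $\g_{-1}$ into $\g_1$ by a random quadratic map. The proof has three parts:
\begin{itemize}
\item[1.] wherever there is entropy in the direction $\g_{-1}$, the shear increases the entropy in the direction $\g_1$, unless the latter is already maximal;
\item[2.] since there is room for only a limited total increase, the entropy in the direction $\g_1$ is maximal at some time and scale, and the total entropy at a fixed scale never decreases;
\item[3.] mixing then gives full dimension in $X$, and full dimension gives equidistribution.
\end{itemize}
The bookkeeping is a finite-scale form of the entropy theory of Ledrappier and Young \cite{LY}. The first part plays the role of the exponential drift of Benoist and Quint \cite{BQ}, and the use of flattening to bound averages of oscillatory integrals comes from \cite{Kh}. The passage from high dimension to equidistribution is standard; compare \cite{BHZ1}.

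\subsection{Entropy at exponential scales}
Suppose that Theorem \ref{equi} is false. Then along a sequence of real numbers $n\to\infty$ there are $x_0\in X$, $L_0\in\mathcal L$ and $f$, all depending on $n$, with $\hgt(x_0)=e^{o(n)}$, $\|f\|\le1$, $\int f\,dm_X=0$ and
\[
\theta:=\int f\big(a_nu(L_0\bb)x_0\big)\,d\mu(\bb)\ge e^{-o(n)}.
\]
For rational $t\ge0$, let $w_t$ be the prefix of $\omega\in\Omega$ which belongs to $\WW(tn)$, and write $w_{t'}=w_tw_{t,t'}$ for $t<t'$. The \emph{state} at time $t$ is the pair
\[
x_t=a_{tn}u(L_0\bb_{w_t})x_0,\qquad L_t=e^{tn}r_{w_t}L_0O_{w_t}.
\]
The matrices $L_t$ stay in a compact subset of $\GL_k(\R)$. With $w=w_{t,t+\tau}$ we have $e^{\tau n}r_w\asymp1$ and
\begin{equation}\label{step}
x_{t+\tau}=a_{\tau n}u(L_t\bb_w)x_t,\qquad L_{t+\tau}=e^{\tau n}r_wL_tO_w.
\end{equation}

The conditional expectations of $f(a_nu(L_0\bb)x_0)$ given the first $j$ letters form a martingale with mean $\theta$ which is bounded by $1$. By optional stopping, the event $B$ that it never falls below $\theta/2$ has probability at least $\theta/2$. On $B$,
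\begin{equation}\label{bad}
\int f\big(a_{(1-t)n}u(L_t\bb)x_t\big)\,d\mu(\bb)\ge\theta/2\qquad(0\le t\le1).
\end{equation}

We shall use countably many random variables $A$, each a function of some $w_t$ and hence taking $e^{O(n)}$ values; tuples of such variables are included among them. We pass to a subsequence and shrink $B$, keeping $\PP(B)\ge e^{-o(n)}$, so that for each $t$ and $A$ the following hold uniformly on $B$ as $n\to\infty$:
\begin{equation}\label{uniform}
r_{w_t}\text{ is constant},\qquad \hgt(x_t)=e^{o(n)},\qquad \PP(A=A(\omega))=e^{-(h(A)+o(1))n},
\end{equation}
where $h(A)$ is a number. To arrange this, consider the first $m$ times and variables. Discard the points where $\hgt(x_t)>e^{n/m}$, and those where $-\frac1n\log\PP(A=A(\omega))$ exceeds a large constant depending on $A$. These sets are exponentially small, by Lemma \ref{nondiv} and by counting. Then use the pigeonhole principle to fix each $r_{w_t}$, which has $n^{O(1)}$ possible values, and to fix each $-\frac1n\log\PP(A=A(\omega))$ to within $1/m$. Finally let $m\to\infty$ slowly and take a diagonal subsequence.

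By \eqref{uniform}, $h(A)$ is the limit of $1/n$ times the Shannon entropy of $A$ for $\PP(\cdot\mid B)$. So $h$ obeys the usual entropy inequalities, and we write $h(A'\mid A)$ and $I(A;A')$ for the associated conditional entropy and mutual information. We say that $A$ \emph{determines} $A'$ if each value of $A$ is compatible on $B$ with $O(1)$ values of $A'$; then $h(A'\mid A)=0$. Two more consequences of \eqref{uniform} will be used.
\begin{itemize}
\item[(E1)] For values occurring together on $B$, the conditional probability of $A'$ given $A$ is $e^{-(h(A'\mid A)+o(1))n}$. Hence each value of $A$ is compatible on $B$ with at most $e^{(h(A'\mid A)+o(1))n}$ values of $A'$.
\item[(E2)] If $A$ is a function of $w_t$, then $h(A,w_{t,t'})=h(A)+h(w_{t,t'})$. Indeed, the two variables are independent for $\PP$ given $r_{w_t}$, which is constant on $B$.
\end{itemize}

\subsection{The flow of entropy between scales}
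Let $R_1,R_0,R_{-1}$ be positive rationals, the largest less than twice the smallest. Call two states $(x,L)$ and $(\exp(v)x,L+M)$ \emph{close} if $|M|\le e^{-R_0n}$ and the components $v_i\in\g_i$ of $v$ satisfy $|v_i|\le e^{-R_in}$. Choose a maximal family of states no two of which are close, and let $D_t(R_1,R_0,R_{-1})$ be a member of it which is close to $(x_t,L_t)$, selected by a fixed rule. The restriction on the $R_i$ makes the quadratic terms of the Baker--Campbell--Hausdorff formula negligible. Therefore states with the same value of $D_t$ are close up to a constant factor, and the states which are close to a given one up to a constant factor give $O(1)$ values.

Write $D_t(R)=D_t(R,R,R)$. Let $[x_t]_R$ and $[L_t]_R$ be nearest points in maximal $e^{-Rn}$-separated sets. Then $D_t(R)$ and the pair $([x_t]_R,[L_t]_R)$ determine each other, and $h(D_t(R))\lesssim R$. On $B$ the injectivity radius at $x_t$ is $e^{-o(n)}$, so exponentially small displacements $v$ are unique. Thus two variables $D_t(\cdot)$ together determine the one whose parameters are the coordinatewise maxima of theirs.

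If two states differing by $(v,M)$ are both continued by $w=w_{t,t+\tau}$, then by \eqref{step} their displacement in $X$ becomes
\begin{equation}\label{displacement}
\Ad(a_{\tau n})\Big(M\bb_w+\Ad(u(L\bb_w))v+O(|M||v|)\Big),
\end{equation}
while $|M|$ changes by a bounded factor. It follows that when $R_1\le R_0\le R_{-1}$,
\begin{equation}\label{transport}
\begin{gathered}
D_t(R_1,R_0,R_{-1})\quad\text{and}\quad D_{t+\tau}(R_1-\tau,R_0,R_{-1}+\tau)\\
\text{determine each other, given }w_{t,t+\tau}.
\end{gathered}
\end{equation}

For rational $0<\tau<R/10$, define
\begin{align*}
\lambda_\tau(t,R)&=h\big(D_t(R+\tau)\mid D_t(R,R+\tau,R+\tau)\big),\\
\beta_\tau(t,R)&=h\big(D_t(R,R,R+\tau)\mid D_t(R)\big),\\
\pi_\tau(t,R)&=h\big(D_{t+\tau}(R)\mid D_t(R),w_{t,t+\tau}\big).
\end{align*}
The first two measure the entropy between the scales $e^{-Rn}$ and $e^{-(R+\tau)n}$ in the directions $\g_1$ and $\g_{-1}$ respectively. Both lie in $[0,k\tau]$. Finally, put
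\[
F(t,R)=h([x_t]_R\mid[L_t]_R)=h(D_t(R))-h([L_t]_R).
\]
This is a Lipschitz function of $R$.

\begin{lemma}\label{flux}
We have
\begin{equation}\label{monotone}
\lambda_\tau(t,R)\le\pi_\tau(t,R)\le\lambda_\tau(t+\tau,R-\tau).
\end{equation}
If $t'=t+m\tau$ and $w=w_{t,t'}$, then, writing $D_t$ for $D_t(R)$,
\begin{equation}\label{balance}
I(w;D_{t'})+h(D_{t'}\mid D_t,w)\le h(D_{t'})-h(D_t)+\sum_{j=1}^m\beta_\tau(t+j\tau,R).
\end{equation}
Moreover,
\begin{equation}\label{Fstep}
F(t+\tau,R)-F(t,R)\ge\lambda_\tau(t,R)-\beta_\tau(t+\tau,R).
\end{equation}
\end{lemma}
\begin{proof}
Let $w=w_{t,t+\tau}$. Given $w$ and $D_t(R,R+\tau,R+\tau)$, the variables $D_{t+\tau}(R)$ and $D_t(R+\tau)$ determine each other, by \eqref{transport}. Since conditioning decreases entropy, this and (E2) give the first inequality in \eqref{monotone}. The second holds because $(D_t(R),w)$ determines $D_{t+\tau}(R-\tau,R,R)$.

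For \eqref{balance}, expand $h(D_t,w,D_{t'})$ in two ways and use (E2) to get
\[
I(w;D_{t'})+h(D_{t'}\mid D_t,w)=h(D_{t'})-h(D_t)+h(D_t\mid D_{t'},w).
\]
The word $w$ determines its subwords $w_{t+(j-1)\tau,t+j\tau}$. Given $w$, the variable $D_{t+j\tau}(R,R,R+\tau)$ determines $D_{t+(j-1)\tau}(R)$. So the last term is at most the sum in \eqref{balance}.

Finally, given $w=w_{t,t+\tau}$, the variables $[L_t]_R$ and $[L_{t+\tau}]_R$ determine each other. Hence
\[
I(w;D_{t+\tau})\ge I(w;[L_{t+\tau}]_R)=h([L_{t+\tau}]_R)-h([L_t]_R).
\]
Substituting this and \eqref{monotone} into \eqref{balance} with $m=1$ gives \eqref{Fstep}.
\end{proof}

\subsection{Gaining entropy from a quadratic shear}
Let $\alpha$ be a decay exponent of $\mu$.

\begin{lemma}\label{oscillatory}
For all $\eta>0$ and $C\ge1$ there is $c>0$ such that the following holds for small $\eps$. Let $(Q_y)$ be finitely many real polynomials on $\R^k$ of degree at most $2$, with coefficients bounded by $C\eps^{-6}$, and let $m_y\ge0$ be weights with sum at most $1$. Suppose that for each $y$, the indices $y'$ for which the Hessians satisfy $\|Q_y''-Q_{y'}''\|\le\eps^{-4}/C$ have total weight at most $\eps^\eta$. Then
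\[
\sum_ym_y\left|\int e^{2\pi iQ_y}\,d\mu\right|\le\eps^c.
\]
\end{lemma}
\begin{proof}
We may assume $\eta\le\alpha/2$. Let $w$ run over $\WW(\frac72\log\frac1\eps)$, and put $\zeta_{y,w}=r_wO_w^{T}\nabla Q_y(\bb_w)$, so that $|\zeta_{y,w}|\le\eps^{-3}$. Linearizing $Q_y$ on each $K_w$ gives
\[
\left|\int e^{2\pi iQ_y}\,d\mu\right|\le\sum_wp_w|\widehat\mu(\zeta_{y,w})|+O(\eps).
\]
If $\|Q_y''-Q_{y'}''\|>\eps^{-4}/C$, then $|\zeta_{y,w}-\zeta_{y',w}|\le2$ forces $K_w$ to lie within $O(\eps^{1/2})$ of a hyperplane depending only on $y,y'$. Such words have total weight $O(\eps^{\alpha/2})$. Thus
\[
\sum_{w,y,y'}p_wm_ym_{y'}\mathbf 1\big[|\zeta_{y,w}-\zeta_{y',w}|\le2\big]\lesssim\eps^\eta.
\]
By (F3) there is $c'>0$ such that the set $\{|\zeta|\le\eps^{-3}:|\widehat\mu(\zeta)|>\eps^{c'}\}$ is covered by $O(\eps^{-\eta/2})$ unit balls. By the Cauchy--Schwarz inequality, the pairs $(y,w)$ with $\zeta_{y,w}$ in this set have total weight $O(\eps^{\eta/4})$. The lemma follows.
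\end{proof}

\begin{proposition}\label{gain}
For every $\eta>0$ there is $c>0$ such that if $\tau<R/100$,
\[
\beta_\tau(t,R)\ge\eta\tau\quad\text{and}\quad\lambda_\tau(t+6\tau,R-\tau)<k\tau,
\]
then $\pi_{6\tau}(t,R)\ge\lambda_{6\tau}(t,R)+c\tau$.
\end{proposition}
\begin{proof}
Write $\eps=e^{-\tau n}$, $\pi=\pi_{6\tau}(t,R)$, $\lambda=\lambda_{6\tau}(t,R)$, $w=w_{t,t+6\tau}$, $D=D_t(R)$, and
\[
y=\big(D,\ D_t(R,R,R+\tau),\ D_t(R,R+6\tau,R+6\tau)\big).
\]
Only values taken on $B$ will be considered. Call a word \emph{active} if it is a value of $w_t$ on $B$.

For each value of $D$, fix the state $(x,L)$ of one active word giving that value. Every other such word has state $(\exp(e^{-Rn}v)x,\,L+e^{-Rn}M)$ with $v$ and $M$ bounded. Attach to it the quadratic map
\[
T(\bb)=M\bb+[L\bb,v_0]+\tfrac12[L\bb,[L\bb,v_{-1}]],
\]
and let $Y=v_1+T(\bb_w)\in\R^k$. By \eqref{displacement}, once $D$ and $w$ are given, knowing $D_{t+6\tau}(R)$ is equivalent to knowing $Y$ to within $O(\eps^6)$. Likewise, knowing $D_{t+6\tau}(R-\tau,R,R)$ is equivalent to knowing $Y$ to within $O(\eps^5)$.

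Let $E=E_{D,w}$ be the $\eps^6$-neighborhood of the set of values of $Y$ at the points of $B$ with the given $D$ and $w$. By (E1) and the second hypothesis, there is $\gamma>0$ such that its Lebesgue measure satisfies
\begin{equation}\label{sparse}
|E|\le\eps^{6k}e^{(\pi+o(1))n},\qquad|E\cap B'|\le\eps^{5k}e^{-\gamma n}
\end{equation}
for every ball $B'$ of radius $\eps^5$.

Next we describe the distribution of $Y$. For each value of $y$ choose one active word giving it, and let $T_y$ and $v^y_{-1}$ be its data. All active words giving $y$ have $T=T_y+O(\eps^6)$. Put $m_y=\PP(y\mid D)$. By (E1) and the first hypothesis, for a given $D$ the values $y$ with $v^y_{-1}$ in a ball of radius $\eps$ have total weight at most $\eps^{\eta/2}$.

Fix a Schwartz function $\chi\ge0$ which is at least $1$ on a large ball and has compactly supported Fourier transform. Define
\[
g_y(\bs)=\EE\Big[\mathbf 1_{w_t\text{ active}}\,\eps^{-6k}\chi\big(\eps^{-6}(\bs-v_1)\big)\Bigm|y\Big],\qquad
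g_{D,\bb}(\bs)=\sum_ym_yg_y(\bs-T_y(\bb)).
\]
These functions have bounded $L^1$ norm. Given $y$, a ball of radius $\eps^6$ for $v_1$ allows $O(1)$ values of $D_t(R+6\tau)$. So (E1) gives
\begin{equation}\label{L2}
\|g_y\|_2^2\lesssim\|g_y\|_\infty\le\eps^{-6k}e^{-(\lambda-o(1))n}.
\end{equation}

Let $\bb$ be the point coded by the letters after $w_t$. It is independent of $w_t$ and has law $\mu$. On $B$, where $r_{w_t}$ is constant, $w$ is a fixed function of these letters; we use this function to define $w$ off $B$ as well. On $B$ we have $Y=v_1+T_y(\bb)+O(\eps^6)$. Therefore
\begin{equation}\label{mass}
\EE\int_{E_{D,w}}g_{D,\bb}\gtrsim\PP(B)\ge e^{-o(n)}.
\end{equation}

Write $g_{D,\bb}=g_{D,\bb}*\Lambda+g'_{D,\bb}$, where $\widehat\Lambda(\xi)=\vartheta(\eps^5\xi)$ for a fixed even smooth cutoff $\vartheta$ equal to $1$ on the unit ball. The second estimate in \eqref{sparse} gives $\|\mathbf 1_E*\Lambda\|_\infty\lesssim e^{-\gamma n}$. So \eqref{mass} also holds for $g'_{D,\bb}$, whose Fourier transform is supported where $\eps^{-5}\le|\xi|\lesssim\eps^{-6}$. For such $\xi$, expanding the square gives
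\[
\int|\widehat g_{D,\bb}(\xi)|^2\,d\mu(\bb)\le\sum_ym_y|\widehat g_y(\xi)|^2\sum_{y'}m_{y'}\left|\int e^{2\pi i\xi\cdot(T_{y'}-T_y)}\,d\mu\right|.
\]
By Lemma \ref{nondeg}, the Hessians of $\xi\cdot T_{y'}$ and $\xi\cdot T_{y''}$ differ by $\gtrsim\eps^{-4}$ whenever $|v^{y'}_{-1}-v^{y''}_{-1}|\ge\eps$. Hence Lemma \ref{oscillatory} bounds the inner sum by $\eps^c$, where $c>0$ is independent of $t$, $R$ and $\tau$. By Plancherel's theorem and \eqref{L2},
\[
\EE\|g'_{D,\bb}\|_2^2\le\eps^{c-6k}e^{-(\lambda-o(1))n}.
\]
Now \eqref{mass}, the Cauchy--Schwarz inequality and \eqref{sparse} give $e^{-o(n)}\le\eps^ce^{(\pi-\lambda)n}$. That is, $\pi\ge\lambda+c\tau$.
\end{proof}

\begin{corollary}\label{dichotomy}
Fix $\eta>0$ and a compact interval $J\subset(0,\infty)$. As $\tau\to0$, all but $O(1/\tau)$ of the points $(t,R)\in(\tau\Z)^2\cap([0,1]\times J)$ satisfy
\[
\beta_\tau(t,R)<\eta\tau\quad\text{or}\quad\lambda_\tau(t+6\tau,R-\tau)=k\tau.
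\]
\end{corollary}
\begin{proof}
These points lie on $O(1/\tau)$ progressions with difference $(6\tau,-6\tau)$. Along each progression, $\lambda_{6\tau}$ is nondecreasing by \eqref{monotone} and stays in $[0,6k\tau]$. At each exceptional point it increases by at least $c\tau$. So each progression contains at most $6k/c$ exceptional points.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{equi}}

\begin{lemma}\label{persist}
For each $R$, the function $F(t,R)$ is nondecreasing in $t\in[0,1]$.
\end{lemma}
\begin{proof}
Fix rationals $t_0<t_1$, an interval $J$ and $\eta>0$. Let $\tau\to0$ through values with $t_0,t_1\in\tau\Z$. By Corollary \ref{dichotomy}, we have $\beta_\tau(t,R)\le\lambda_\tau(t+6\tau,R-\tau)+\eta\tau$ at all but $O(1/\tau)$ grid points. Sum \eqref{Fstep} over the grid points of $[t_0,t_1)\times J$ and multiply by $\tau$. The exceptional points, and the points within $7\tau$ of the boundary, contribute $O(\tau)$. In the limit,
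\[
\int_J\big(F(t_1,R)-F(t_0,R)\big)\,dR\ge-\eta|J|.
\]
Since $\eta$ and $J$ are arbitrary and $F$ is Lipschitz in $R$, the lemma follows.
\end{proof}

\begin{lemma}\label{saturated}
There are $t,R,\tau$ with $t+R+\tau<1$ and $\lambda_\tau(t,R)=k\tau$.
\end{lemma}
\begin{proof}
Fix a small $\sigma$ with $1/(2\sigma)\in\N$, and let $\tau\to0$ with $\sigma/\tau\in\N$. Take $R\in[\sigma^2,2\sigma^2]$ and $R'\in[2\sigma,3\sigma]$. For $t\in\sigma\Z$, put $w=w_{t,t+\sigma}$ and
\[
z_j=a_{j\tau n}u(L_t\bb_w)x_t\quad(0\le j\le\sigma/\tau),\qquad A=([z_j]_R)_j.
\]
Since $z_j=a_{(j\tau-\sigma)n}x_{t+\sigma}$ and $R'\ge R+\sigma$, the variable $D_{t+\sigma}(R')$ determines $A$. Also $z_j=u(L_{t+j\tau}\bb_{w'})x_{t+j\tau}$, where $w'=w_{t+j\tau,t+\sigma}$. Hence
\begin{equation}\label{itinerary}
h(A\mid w)\le O(R)+\sum_{0\le j<\sigma/\tau}\pi_\tau(t+j\tau,R).
\end{equation}

We claim that $h(A)\ge\alpha\sigma$. On $B$, the injectivity radius at each $z_j$ is much larger than some $\iota=e^{-o(n)}$. Take two points of $B$ with the same $w_t$ and $A$, whose values of $L_t\bb_w$ differ by a vector $\bs$ with $|\bs|\le\iota$. Their points $z_j$ differ by $u(e^{j\tau n}\bs)$ and are within $O(e^{-Rn})$ of each other. So $e^{j\tau n}|\bs|\le\iota$ implies $e^{j\tau n}|\bs|\lesssim e^{-Rn}$. As $\tau<R$, induction on $j$ gives $|\bs|\le e^{-\sigma n}$. Thus $w_t$ and $A$ confine $\bb_w$ to $e^{o(n)}$ balls of radius $e^{-\sigma n}$. Each value of $A$ therefore has probability at most $e^{-(\alpha\sigma-o(1))n}$ on $B$, which proves the claim.

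It follows that $I(w;D_{t+\sigma}(R'))\ge\alpha\sigma-h(A\mid w)$. Put
\[
\Sigma(R)=\sum_{t\in\tau\Z\cap(0,1/2]}\beta_\tau(t,R).
\]
Summing \eqref{balance} over steps of length $\tau$, and then over steps of length $\sigma$, gives
\begin{align*}
\sum_{t\in\tau\Z\cap[0,1/2)}\pi_\tau(t,R)&\le O(R)+\Sigma(R),\\
\sum_{t\in\sigma\Z\cap[0,1/2)}I(w_{t,t+\sigma};D_{t+\sigma}(R'))&\le O(R')+\Sigma(R').
\end{align*}
Together with \eqref{itinerary}, these yield
\[
\Sigma(R)+\Sigma(R')\ge\alpha/2-O(R/\sigma+R')\ge\alpha/4
\]
if $\sigma$ is small enough. So $\Sigma\ge\alpha/8$ at every grid point of one of our two intervals. Since $\beta_\tau\le k\tau$, there are $\gtrsim\tau^{-2}$ grid points with $t\le1/2$, with $R$ in that interval, and with $\beta_\tau(t,R)\ge\alpha\tau/8$. When $\tau$ is small, one of them is not exceptional in Corollary \ref{dichotomy}.
\end{proof}

\begin{lemma}\label{full}
There is $t_0<1$ such that $F(t_0,R')\ge R'\dim G$ for all small $R'$.
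\end{lemma}
\begin{proof}
Take $t,R,\tau$ from Lemma \ref{saturated}. Put $t_0=t+R+\tau/2$, $w=w_{t,t_0}$ and $D=D_t(R,R+\tau,R+\tau)$. Fix a point of $B$, with state $(x,L)$ at time $t$, and consider all points of $B$ with the same $D$ and $w$. For each of them, $x_t$ is within $O(e^{-(R+\tau)n})$ of $u(e^{-Rn}\bs)x$ for some bounded $\bs$. Knowing $D_t(R+\tau)$ is equivalent to knowing $\bs$ to within $O(e^{-\tau n})$. By \eqref{step}, $x_{t_0}$ is within $O(e^{-\tau n/2})$ of
\[
a_{\tau n/2}u(\bs)z,\qquad\text{where }z=a_{Rn}u(L\bb_w)x.
\]
The point $z$ is at bounded distance from the value of $x_{t+R}$ at our fixed point of $B$, so $\hgt(z)=e^{o(n)}$.

Let $\rho=e^{-R'n}$, with $R'$ small compared with $\tau$. For any ball $B'\subset X$ of radius $O(\rho)$, we claim that
\begin{equation}\label{horosphere}
\big|\{\bs=O(1):a_{\tau n/2}u(\bs)z\in B'\}\big|\le e^{o(n)}\rho^{\dim G}.
\end{equation}
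Indeed, cut the plaque $\{u(\bs)z\}$ into $e^{o(n)}$ pieces smaller than the injectivity radius, and thicken each by $\rho$ along $\g_0\oplus\g_{-1}$, which the flow does not expand. Apply \eqref{mixing} to Lipschitz bump functions on the $O(\rho)$-neighborhoods of the piece and of $B'$. If $\ell$ is the contribution of the piece to \eqref{horosphere}, we get
\[
\ell\rho^{\dim G-k}\lesssim\rho^{2\dim G-k}+\rho^{-2}\|a_{\tau n/2}\|^{-\kappa_0}.
\]
The last term is negligible when $R'$ is small, and the claim follows.

By \eqref{horosphere}, $h(D_t(R+\tau)\mid D,w,[x_{t_0}]_{R'})\le k\tau-R'\dim G$. On the other hand, $h(D_t(R+\tau)\mid D,w)=k\tau$ by (E2). Hence $h([x_{t_0}]_{R'}\mid D,w)\ge R'\dim G$. Since $(D,w)$ determines $[L_{t_0}]_{R'}$, this proves the lemma.
\end{proof}

Let $m>0$ be a small rational number. By Lemmas \ref{persist} and \ref{full},
\begin{equation}\label{fulldim}
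F(1-m,2m)\ge2m\dim G.
\end{equation}
The function $\bar f(x,L)=\int f(a_{mn}u(L\bb)x)\,d\mu(\bb)$ has Lipschitz constant $O(e^{mn})$. The pairs with $|\bb-\bb'|<e^{-mn/2}$ have $\mu\times\mu$-measure $O(e^{-\alpha mn/2})$, so \eqref{mixing} gives
\[
\int\bar f(x,L)^2\,dm_X(x)=\iint\big\langle f\circ u(e^{mn}L(\bb-\bb')),f\big\rangle\,d\mu(\bb)\,d\mu(\bb')\lesssim e^{-cmn}
\]
for some $c>0$. By \eqref{bad}, $\bar f\ge\theta/4$ within $O(e^{-2mn})$ of every value of $(x_{1-m},L_{1-m})$ on $B$. By Chebyshev's inequality, each value of $[L_{1-m}]_{2m}$ is therefore compatible on $B$ with at most $e^{(2m\dim G-cm+o(1))n}$ values of $[x_{1-m}]_{2m}$. This contradicts \eqref{fulldim} and proves Theorem \ref{equi}.\qed

\section{Proof of the Main Result}

We prove Theorems \ref{flag} and \ref{main} together. Heights and distances will matter only up to constant factors, and on a compact part of an affine quadric the affine and projective ones are comparable. From now on $p_i=r_i^\delta$.

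\subsection{Reduction to shrinking targets}
By irreducibility the vectors $u(\bs)\ee$ span $\R^N$. In particular, the weights of $a_t$ on $\R^N/\R\ee$ are at least $1-1/c_0$. The charts $\bs\mapsto g^{-1}u(-\bs)[\ee]$, $g\in G$, cover $Z$. After cutting $K$ into finitely many pieces $K_w$, we may therefore assume that
\[
\Psi(\bb)=g^{-1}u(-\Phi(\bb))[\ee],
\]
where $\Phi$ is a diffeomorphism between open subsets of $\R^k$. By (F2), $\nu=\Phi_*\mu$ is absolutely friendly. Put $z_t(\bb)=a_tu(\Phi(\bb))g\Z^N$, and regard $z_t$ also as a function on $\Omega$.

Let $X_\rho^\theta$ be the open set of lattices in $X$ which contain a vector $\lambda u(\bs)\ee$ with $0<|\lambda|^{c_0}<\theta\rho$ and $|\bs|<\theta$. Put
\[
A(t,\rho)=\{z_t\in X^1_\rho\}\subset\Omega.
\]
If $[\pp]\in Z$ is a rational point near $S$, then $g\pp=\lambda u(-\bs)\ee$ with $|\lambda|\asymp\|\pp\|$, and
\begin{equation}\label{dani}
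a_tu(\Phi(\bb))g\pp=\lambda e^{-t/c_0}u\big(e^t(\Phi(\bb)-\bs)\big)\ee.
\end{equation}
So $A(t,\rho)$ is the event that some rational point has $|\lambda|^{c_0}<\rho e^t$ and $|\Phi(\bb)-\bs|<e^{-t}$.

\begin{proposition}\label{targets}
There is $\gamma_0\in(0,\delta)$ with the following property. Let $0\le\gamma<\gamma_0$ and $s=\delta-\gamma$, and let $(\rho_j)$ be any nonnegative sequence. Then $\limsup_jA(j,\rho_j)$ has zero or full $\HH^s$-measure according as $\sum_j\rho_j^ke^{\gamma j}$ converges or diverges.
\end{proposition}

This implies the theorems. If $\psi\not\to0$, we may replace it by $\min(\psi(q),q^{-c_0})$, for which the series still diverges. So let $\psi\to0$. Let $q_j$ be the largest $q$ with $\psi(q)\ge e^{-j}$, or $0$ if there is none, and put $\rho_j=q_j^{c_0}e^{-j}$. Up to finitely many terms, $\psi(q)^{k-\gamma}\asymp\sum_{j:q\le q_j}e^{-(k-\gamma)j}$. Hence $\sum_qq^{kc_0-1}\psi(q)^{k-\gamma}$ converges if and only if $\sum_j\rho_j^ke^{\gamma j}$ does. Apart from the countably many rational points, the set $W_Z(\psi)\cap S$ contains the image of $\limsup A(j+C,\rho_j/C')$ and is contained in the image of $\limsup A(j-C,C'\rho_j)$, for suitable constants $C\in\N$ and $C'$. These constants do not affect convergence.

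\subsection{Measuring the targets}

\begin{lemma}\label{bumps}
For small $\rho$ there are functions $0\le f^-_\rho\le\mathbf 1_{X^1_\rho}\le f^+_\rho$ with
\[
\int f_\rho^\pm\,dm_X\asymp\rho^k,\qquad\|f^\pm_\rho\|\lesssim1,\qquad\mathcal S(f^\pm_\rho)\lesssim\rho^{k/2}.
\]
\end{lemma}
\begin{proof}
A fixed neighborhood of the identity in $G$ maps $X^{1/2}_\rho$ into $X^1_\rho$ and $X_\rho^1$ into $X_\rho^2$. We convolve the indicator functions of $X^{1/2}_\rho$ and $X^2_\rho$ with a fixed smooth bump function. It remains to show that both sets have measure $\asymp\rho^k$.

Let $H$ be the stabilizer of $\ee$. In the coordinates $u(\bs)a_t\ee$, the invariant measure on $G/H$ is $e^{-kt}\,d\bs\,dt$. So the vectors in the definition of $X_\rho^\theta$ form a set of measure $\asymp\rho^k$. The parabolic subgroup stabilizing a rational point of $Z$ is maximal, because its unipotent radical is abelian. Hence the identity component of the stabilizer of the corresponding vector has no nontrivial rational characters, and this stabilizer meets $\Gamma$ in a lattice. Also, $\Gamma$ has finitely many orbits on the rational points of $Z$. See \cite{Bo} for both facts. Unfolding the sum over each orbit of primitive vectors gives $m_X(X_\rho^2)\lesssim\rho^k$.

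For the lower bound, consider the elements $u(\bs)a_th$ with $|\bs|<1/2$, $\rho/4<e^{-t}<\rho/2$, and $h$ in a small fixed neighborhood of the identity in $H$. They form a set of Haar measure $\asymp\rho^k$ which projects into $X^{1/2}_\rho$. Suppose that $g_1$ and $g_1g_2$ belong to it, with $g_2\in\Gamma$. Then $|g_1g_2\ee|\lesssim\rho^{1/c_0}$, whereas $|g_1\pp|\gtrsim\rho^{1/c_0-1}$ for all $\pp\in\Z^N\setminus\R\ee$. So $g_2\ee=\pm\ee$. The two elements then have the same $\bs$ and $t$, so $g_2$ is near the identity and hence trivial. Thus the projection is injective on this set.
\end{proof}

\begin{lemma}\label{local}
There is $\kappa\in(0,1)$ such that for $0\le\tau\le t/2$, the errors $\Delta_w=\big|\EE[f(z_{t+\tau})\mid[w]]-\int f\,dm_X\big|$, $w\in\WW(t)$, satisfy
\[
\Delta_w\lesssim\hgt(z_t(\bb_w))e^{-\kappa\tau}\|f\|,\qquad\sum_wp_w\Delta_w\lesssim e^{-\kappa\tau}\|f\|.
\]
Moreover, the words $w\in\WW(t)$ with $\hgt(z_t(\bb_w))>M$ have total weight $O(M^{-\kappa})$.
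\end{lemma}
\begin{proof}
We linearize the chart, as in \cite{Shao}. We have $\Phi(\phi_w(\bb))=\Phi(\bb_w)+e^{-t}L\bb+O(e^{-2t})$, with $L$ in a fixed compact subset of $\GL_k(\R)$. So $z_{t+\tau}(\phi_w(\bb))$ is within $O(e^{-\tau})$ of $a_\tau u(L\bb)z_t(\bb_w)$, and Theorem \ref{equi} gives the first estimate. The height of $z_t$ varies by a bounded factor on $K_w$, so the last assertion follows from Lemma \ref{nondiv} applied to $\nu$. The second estimate follows from the other two after decreasing $\kappa$.
\end{proof}

\subsection{Finishing the proof of Proposition \ref{targets}}
Write $A_j=A(j,\rho_j)$.

\medskip\noindent\emph{Convergence.} A cylinder from $\WW(j)$ which meets $A_j$ is contained in $A(j-C,e^C\rho_j)$, for a constant $C$. By Lemmas \ref{bumps} and \ref{local}, this event has probability $\lesssim\rho_j^k+e^{-\kappa j/3}$. So the sum of $r_w^s$ over these cylinders is $\lesssim e^{\gamma j}(\rho_j^k+e^{-\kappa j/3})$. This is summable in $j$ if $\gamma<\kappa/3$, and then the limsup set is $\HH^s$-null.

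\medskip\noindent\emph{Divergence, $\gamma=0$.} We may assume that all $\rho_j$ are small. Let $f_j=f^-_{\rho_j}$ and $m_j=\int f_j\,dm_X$, so that $\sum m_j=\infty$. Put $\xi_j=f_j(z_j)-m_j$, and let $i\le j$.

If $j-i\le\kappa j/10$, apply Lemma \ref{local} at time $i$ to $(f_i-m_i)\cdot(f_j-m_j)\circ a_{j-i}$, whose norm is $O(e^{j-i})$. Together with \eqref{mixing}, this gives
\[
|\EE\xi_i\xi_j|\lesssim e^{-c(j-i)}\sqrt{m_im_j}+e^{-cj}
\]
for some $c>0$. If $j-i>\kappa j/10$, put $\tau=\kappa j/20$. Then $\xi_i$ varies by $O(e^{-\tau})$ on each cylinder from $\WW(j-\tau)$, and Lemma \ref{local} gives $|\EE\xi_i\xi_j|\lesssim e^{-\kappa\tau}$. Hence
\[
\EE\Big(\sum_{j\le J}\xi_j\Big)^2\lesssim1+\sum_{j\le J}m_j.
\]
By Chebyshev's inequality, $\sum f_j(z_j)=\infty$ almost surely.

\medskip\noindent\emph{Divergence, $\gamma>0$.} Put $d_j=\rho_j^ke^{\gamma j}$. By decreasing the $\rho_j$ and omitting some indices, we may assume that $j^{-2}\le d_j\le1$ for all remaining $j$, while still $\sum d_j=\infty$. Put $\tau_j=4\gamma j/\kappa^2$, which is at most $j/3$ when $\gamma_0$ is small.

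Following an idea of He and Liao \cite{HL2}, we discard the cylinders which are high in the cusp. Call $w\in\WW(j-\tau_j)$ \emph{good} if $\hgt(z_{j-\tau_j}(\bb_w))\le e^{\kappa\tau_j/2}$, and let $A_j'$ be the part of $A_j$ lying in good cylinders. By Lemma \ref{local}, the other cylinders have total measure $O(e^{-2\gamma j})$, and for good $w$ the error $\Delta_w$ is $O(e^{-2\gamma j}\|f\|)$. Since $e^{-2\gamma j}=o(\rho_j^k)$, for large $j$ we get
\begin{equation}\label{good}
\PP(A_j\cap[w])\asymp\rho_j^kp_w\qquad\text{for all good }w.
\end{equation}

For smaller cylinders we use the simplex argument behind \eqref{fms}. We claim that there is $\beta>0$, independent of $\gamma$, such that for large $j$,
\begin{equation}\label{simplex}
\PP(A_j\cap[w])\lesssim(e^{-j}/r_w)^\beta p_w\qquad\text{if }e^{-j}\le r_w\le e^{-j+\tau_j}.
\end{equation}
Suppose first that $e^{-j}\le r_w\le ce^{-j}/\rho_j$, with $c$ a small constant. Apply \eqref{dani} with $e^{-t}=r_w$ and $\bb=\bb_w$. All the rational points responsible for $A_j\cap[w]$ give vectors of length less than $1$ in a unimodular lattice, so these vectors lie in a hyperplane. Since the vectors $u(-\bs)\ee$ span $\R^N$, the corresponding points $\bs$ are zeros of a nonzero polynomial of bounded degree. By (F1) and Ahlfors regularity, $\PP(A_j\cap[w])\lesssim(e^{-j}/r_w)^{\alpha'}p_w$. A larger cylinder can be cut into cylinders of size $\asymp ce^{-j}/\rho_j$, which gives the bound $O(\rho_j^{\alpha'}p_w)$. In the range of \eqref{simplex} we have $\rho_j\le e^{-\gamma j/k}\le(e^{-j}/r_w)^{\kappa^2/(4k)}$. So the claim holds with $\beta=\alpha'\kappa^2/(4k)$. We require $\gamma_0<\beta$.

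For $E\subset\Omega$, let $\mathcal M(E)$ be the infimum of the \emph{cost} $\sum r_w^s$ over all covers of $E$ by cylinders. Consider the open sets $E_J=\bigcup_{j\ge J}A_j$. Fix $J$ and a word $v$. Choose a finite set $\mathcal J$ of sufficiently large indices with $r_v^{-\gamma}\le\sum_{j\in\mathcal J}d_j\le2r_v^{-\gamma}$, and let
\[
\Theta=\sum_{j\in\mathcal J}e^{\gamma j}\,\PP|_{A_j'\cap[v]}.
\]
By \eqref{good}, the total mass of $\Theta$ is $\gtrsim r_v^{-\gamma}p_v=r_v^s$. For $[w]\subset[v]$, split the indices according as $r_w>e^{-j+\tau_j}$, or $e^{-j}\le r_w\le e^{-j+\tau_j}$, or $r_w<e^{-j}$. Using \eqref{good}, \eqref{simplex} and the trivial bound in the three ranges, we obtain
\[
\Theta([w])\lesssim p_w\Big(r_v^{-\gamma}+\sum_{e^{-j}\le r_w}e^{\gamma j}(e^{-j}/r_w)^\beta+\sum_{e^{-j}>r_w}e^{\gamma j}\Big)\lesssim r_w^s.
\]
Hence $\mathcal M(E_J\cap[v])\ge cr_v^s$, with $c>0$ independent of $J$ and $v$.

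The rest is a version of Falconer's large intersection argument \cite{Fa}. We first remove the constant $c$. Choose $t$ so large that every $w\in\WW(t)$ satisfies $r_w<r_v$ and $cr_w^{-\gamma}\ge r_v^{-\gamma}$. Consider a cover of $E_J\cap[v]$ by subcylinders of $[v]$. Each member $[w']$ costs at least $r_v^{-\gamma}p_{w'}$. If $w\in\WW(t)$ and $[w]\subset[v]$ is contained in no member, then the members inside $[w]$ cost at least $cr_w^s\ge r_v^{-\gamma}p_w$. Adding these contributions gives
\begin{equation}\label{content}
\mathcal M(E_J\cap[v])\ge r_v^{-\gamma}p_v=r_v^s.
\end{equation}

Now fix a cover of $\bigcap_JE_J$ by cylinders. Call $[v]$ \emph{cheap} if it is contained in no member of the cover and the members inside it cost less than $r_v^s$. For every $J$, a cheap cylinder $[v]$ contains a strictly smaller cheap cylinder lying in $E_J$. To see this, write $E_J\cap[v]$ as a disjoint union of strictly smaller cylinders. If none of them were cheap, we could replace each one that lies in a member of the cover by that member and keep the others. The result would be a cover of $E_J\cap[v]$ of cost less than $r_v^s$, contrary to \eqref{content}.

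Starting from one cheap cylinder we would thus obtain a nested sequence of them, shrinking to a point of $\bigcap_JE_J$ which is not covered. So there are no cheap cylinders. Consequently, for each $t$, every cover by sufficiently small cylinders costs at least $\sum_{v\in\WW(t)}r_v^s\ge e^{\gamma t}$. It follows that $\HH^s(\limsup A_j)=\infty$. This proves Proposition \ref{targets}, and with it Theorems \ref{main} and \ref{flag}.\qed

\begin{proof}[Proof of Corollary \ref{dimension}]
Put $s(c)=\delta-k(1-1/c)$, and define $c_1$ by $s(c_1)=s_0$. For $\psi(q)=q^{-c}$, the series in Theorem \ref{main} diverges exactly when $s\le s(c)$. Hence for $1\le c<c_1$ the set $W_Z(\psi)\cap S$ has dimension $s(c)$ and positive $\HH^{s(c)}$-measure. The set $W_{c,Z}\cap S$ is the increasing union of the corresponding sets for a sequence $c'\downarrow c$. So it has dimension $s(c)$ and is $\HH^{s(c)}$-null. Removing it from $W_Z(\psi)\cap S$ leaves a subset of $\{\omega_Z=c\}$ of dimension $s(c)$. The opposite inequality follows from the result for exponents $c'\uparrow c$, and is trivial when $c=1$.
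\end{proof}

\end{document}
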